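# Dynamical bulk universality and the SDE gap for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kawamoto and Osada proved that the stationary GUE dynamics, seen from a bulk point, converges to the infinite Dyson model, and that the external drift disappears in the limit. We prove this for every $\beta>0$, every confining $C^2$ potential and every point of positive equilibrium density. Static universality is not assumed. The proof rests on a general theorem: for every $\beta>0$, convergence of the Stieltjes transform at time zero implies convergence of the labelled paths. We also prove strong existence and pathwise uniqueness for the infinite Dyson equation, including the colliding regime $0<\beta<1$.

## 1. Introduction

Fix $\beta>0$ and put $\kappa=\beta/2$. Let $(B_j)_{j\in\mathbb Z}$ be independent Brownian motions. Random initial data are always independent of them. The $\beta$-ensemble with potential $V$, seen from the point $\theta$, is the law of $N$ ordered points with density proportional to
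$$\prod_{j<k}|x_j-x_k|^\beta\prod_j e^{-\beta N V(\theta+x_j/N)}.\tag{1}$$
We consider the $N$-particle system
$$dX_j=dB_j+\kappa\sum_{k\ne j}\frac{dt}{X_j-X_k}-\kappa\,g_N(X_j)\,dt,\tag{2}$$
which preserves (1) when $g_N(x)=V'(\theta+x/N)$, and the infinite Dyson equation
$$dX_j=dB_j+\kappa\lim_{L\to\infty}\sum_{k\ne j,\ |X_k|<L}\frac{dt}{X_j-X_k}-\kappa a\,dt,\qquad j\in\mathbb Z.\tag{3}$$
Solutions are required to be continuous, adapted and weakly ordered, with $\int_0^T|X_j-X_k|^{-1}dt<\infty$ for $j\neq k$.

### 1.1 Previous results

Kawamoto and Osada [KO1] treat $\beta=2$, $V(x)=x^2/2$ and $|\theta|<\sqrt2$. They show that the stationary solution of (2) converges to a solution of (3) with $a=0$, although the formal limit has $a=\theta$. They call this the *SDE gap*. With the same initial law and $g_N(x)=x/N$ they obtain $a=-\theta$. The strongest related results that we know are the following.

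* Kawamoto and Osada [KO2] deduce dynamical convergence from locally uniform convergence of correlation functions. Their bulk applications are $\beta=2$ with analytic $V$, and $\beta=1,4$ with polynomial $V$.
* For $\beta\ge1$, Tsai [Ts] constructs strong solutions of (3) when $x_j=j/\rho+O(|j|^{1-\alpha})$ for some $\alpha>0$. He proves uniqueness, and convergence of truncations, under an additional moment condition on the gaps.
* Assiotis and Li [AL], extending [KT], use an enlarged space of initial data.
  * For $\beta=2$ they prove convergence of finite-dimensional distributions under essentially optimal conditions, and convergence of paths under a separation condition.
  * For $\beta\ge1$ and $g_N=0$ they prove almost sure convergence to (3), for initial data in Tsai's class and controlled approximations with uniformly bounded gaps.
  * They leave open the labelled equations for very dense configurations and for a positive quadratic parameter (our $b$ below).
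* For $0<\beta<1$, the construction of strong solutions of (3) is stated as open in [AS1]. Weak solutions associated with $\mathrm{Sine}_\beta$ were recently constructed by S. Osada [O].

### 1.2 Results

Put
$$q(x)=(1+x^2)^{-1/2},\qquad p=q^2,\qquad F(x)=xq(x),$$
extended continuously to $[-\infty,\infty]$. Then $F'=q^3$ and $p=1-F^2$.

Fix $\rho>0$. A nondecreasing real sequence $(x_j)_{j\in\mathbb Z}$ is *regular* if $x_j/j\to1/\rho$ as $|j|\to\infty$ and $P_L=\sum_{|x_j|<L}x_jp(x_j)$ converges as $L\to\infty$. A path is *regular* if both limits are locally uniform in time. For a regular sequence set
$$s(z)=\lim_{L\to\infty}\sum_{|x_j|<L}\frac1{x_j-z}.$$
For regular paths, the cutoffs $|X_k|<L$, $|X_k-X_j|<L$ and $|k-j|<\rho L$ give the same equation (3), since they differ by $o(L)$ terms of size $O(1/L)$.

**Theorem 1 (universality and the SDE gap).** *Let $\beta>0$, and let $V\in C^2(\mathbb R)$ satisfy $xV'(x)\to+\infty$ as $|x|\to\infty$. Let $\rho_V$ be the continuous density of the equilibrium measure (§6.1), and suppose $\rho:=\rho_V(\theta)>0$.*

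*Let $X^N$ solve (2) with $g_N(x)=U'(\theta+x/N)$, where either $U=V$ or $U'$ is Lipschitz. Start it from (1), labelled so that $X^N_0(0)\le0<X^N_1(0)$.*

*Then, for every $k$, $(X^N_j)_{|j|\le k}$ converges in law in $C([0,\infty),\mathbb R^{2k+1})$ to $(X_j)_{|j|\le k}$. Here $X$ is the regular solution of (3) with*
$$a=U'(\theta)-V'(\theta),$$
*started from the $\mathrm{Sine}_\beta$ process of intensity $\rho$.*

The two theorems of [KO1] correspond to $\beta=2$ and $V=x^2/2$, with $U=V$ and $U=(x-\theta)^2/2$ respectively. Other almost surely continuous labellings, such as labelling by distance from the origin, follow by continuous mapping.

At time zero, Theorem 1 contains fixed-energy bulk universality. Static universality is known for smoother potentials under assumptions on the equilibrium measure; see [BEY, Sh, BFG, LSY] and the recent approaches [BH, ChL]. We know no reference in the present generality, so we prove it here.

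**Theorem 2 (the infinite equation).** *For every $\beta>0$, every $a\in\mathbb R$ and every regular initial sequence, equation (3) has a strong regular solution. It is pathwise unique among regular solutions.*

This settles the case $0<\beta<1$. For $\beta\ge1$ it removes the rate and the gap condition of [Ts].

Both theorems come from a result that needs no asymptotic density. A *state* is a pair $\omega=(x,\zeta)$, where $\zeta\in\mathbb C$ and $(x_j)_{j\in\mathbb Z}$ is nondecreasing in $[-\infty,\infty]$. We require that $x_j\to\pm\infty$ as $j\to\pm\infty$ and that
$$b(\omega):=\operatorname{Im}\zeta-\sum_jp(x_j)\ge0 .$$
The Stieltjes transform of a state is
$$\begin{aligned}m_\omega(z)&=\operatorname{Re}\zeta+bz+\sum_j\Big(\frac1{x_j-z}-x_jp(x_j)\Big)\\&=\operatorname{Re}\zeta+z\operatorname{Im}\zeta+(1+z^2)\sum_j\frac{p(x_j)}{x_j-z}.\end{aligned}\tag{4}$$
Infinite coordinates contribute zero, and $m_\omega(\mathrm i)=\zeta$. For a finite set $I$ write $m^I(z)=m(z)-\sum_{j\in I}(x_j-z)^{-1}$. The space $\mathcal S$ of states carries the metric given by
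$$d(\omega,\tilde\omega)^2=D+|\zeta-\tilde\zeta|^2,\qquad D=\sum_j\big(F(x_j)-F(\tilde x_j)\big)^2 .$$

A continuous adapted process $\omega_t=(X(t),\zeta_t)$ in $\mathcal S$ is *admissible* if each coordinate is either always finite or constantly $\pm\infty$, and $|X_j-X_k|^{-1}$ is locally integrable in time for finite coordinates with $j\ne k$. Writing $m_t=m_{\omega_t}$, consider
$$dX_j=dB_j-\kappa\,m_t^{\{j\}}(X_j)\,dt\qquad(X_j\text{ finite}),\tag{P}$$
$$dm_t(z)=-\sum_j\frac{dB_j}{(X_j-z)^2}+\Big(\kappa m_tm_t'+\frac{1-\kappa}2m_t''\Big)(z)\,dt.\tag{Z}$$
A *solution in $\mathcal S$* is an admissible process satisfying (P), and (Z) at $z=\mathrm i$.

We view a solution of (2) as a process $\omega^N$ in $\mathcal S$ by padding with $\pm\infty$ and setting $m^N_t(z)=g_N(0)+\sum_j(X^N_j(t)-z)^{-1}$.

**Theorem 3 (static convergence implies dynamical convergence).** *Let $\beta>0$.*

*(a) Let $\omega_0\in\mathcal S$, $b=b(\omega_0)$ and $T_*=1/(\kappa b)\in(0,\infty]$. There is a pathwise unique strong solution in $\mathcal S$ on $[0,T_*)$. It depends continuously in probability on $\omega_0$, and satisfies (Z) for all $\operatorname{Im}z>0$. Moreover $b(\omega_t)=b/(1-\kappa bt)$, so the lifetime is exactly $T_*$.*

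*(b) Let $g_N$ be locally Lipschitz and let $X^N$ be non-exploding solutions of (2). Suppose that $\omega_0^N\to\omega_0$ in law, that $T<T_*(\omega_0)$ almost surely, and that for every $R$*
$$\int_0^T\mathbf 1_{\{|\zeta^N_t|\le R\}}\sum_jp(X^N_j)\,|g_N(X_j^N)-g_N(0)|\,dt\to0\quad\text{in probability}.\tag{E}$$
*Then $\omega^N\to\omega$ in law in $C([0,T],\mathcal S)$. The convergence holds in probability if it does at time zero and the same Brownian motions are used.*

*Condition (E) is automatic if $|g_N(x)-g_N(0)|\le\varepsilon_N|x|$ with $\varepsilon_N\sqrt N\to0$.*

By Lemma 4 below, the hypothesis $\omega_0^N\to\omega_0$ asks only that each particle and one complex number converge. It is necessary, being the conclusion at $t=0$. Thus the essentially optimal criterion of [AL] holds for every $\beta>0$, for labelled paths, and with an external field. The system (P), (Z) supplies labelled equations for all states.

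**Method and credit.** The new ingredient is Lemma 5. It shows that, in the coordinates $F(x_j)$, the renormalised interaction satisfies a one-sided Lipschitz bound in $\ell^2$ with no information about gaps.

The enlarged state space and equation (Z) follow [AL, HZ]. Coupling two Dyson motions by the same noise is as in [BEYY]. In §6, the use of the loop equation follows [BMP]. Translation invariance is proved by a Mermin–Wagner argument, as in [AS2, ChL]. Uniqueness uses strict convexity in the gaps, as in [EHL].

Throughout, $\chi$ is a smooth even function with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$.

## 2. Preliminaries

**Lemma 4.** *The space $\mathcal S$ is complete and separable. We have $\omega^n\to\omega$ if and only if $\zeta^n\to\zeta$ and $x^n_j\to x_j$ for every $j$. The sets $\{x_0\le0\le x_1,\ |\zeta|\le R\}$ are compact. The function $m^I_\omega(z)$ is jointly continuous in $(\omega,z)$ wherever $z\notin\{x_j:j\notin I\}$.*

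*Proof.* Suppose $x_{-k}<-L$ and $x_k>L$. Since $1-|F|\le p$, the indices $|j|\ge k$ contribute at most $|\zeta|/L^2$ to $\sum(1-|F(x_j)|)^2$. For bounded $z$, they contribute $O(|\zeta|/L)$ to the last series in (4). These bounds reduce the statements on convergence and continuity to finitely many coordinates.

The topology is therefore that of a subspace of a countable product, which is separable. The constraint $b\ge0$ is closed by Fatou's lemma. This gives completeness and, by a diagonal argument, compactness. ∎

We use the following standard facts about Nevanlinna functions, where $L\ge1$:
$$|m'(z)|\le\frac{\operatorname{Im}m(z)}{\operatorname{Im}z}=b+\sum_j\frac1{|x_j-z|^2},\qquad \lim_{L\to\infty}\frac{m(\mathrm iL)}L=\mathrm ib,\qquad|m(\mathrm i)|\le2L|m(\mathrm iL)|.\tag{5}$$
The last follows from the Herglotz representation of $z\mapsto m(Lz)$, since $|\frac{1+xz}{x-z}|\le L$ at $z=\mathrm i/L$.

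The two lines of (4) give two forms of the drift:
$$-m^{\{j\}}(x_j)=-\operatorname{Re}\zeta-bx_j+x_jp(x_j)+\sum_{k\ne j}p(x_k)\frac{1+x_jx_k}{x_j-x_k},\tag{6}$$
$$-m^{\{j\}}(x_j)=-\operatorname{Re}\zeta-x_j\operatorname{Im}\zeta+2x_jp(x_j)+\frac1{p(x_j)}\sum_{k\ne j}\frac{p(x_k)}{x_j-x_k}.\tag{7}$$
Under (P), write Itô's formula for $\sum f(X_j)$ using (6). Each particle contributes $\mathcal Af$ to the drift, and each unordered pair contributes $\kappa k_f$, where, with $h=f'/p$,
$$\mathcal Af=\tfrac12f''+\kappa(xp-\operatorname{Re}\zeta-bx)f',\qquad k_f(x,y)=p(x)p(y)(1+xy)\frac{h(x)-h(y)}{x-y}.\tag{8}$$

**Finite systems.** Cépa and Lépingle [CeL, §3] prove that for every $\kappa>0$, Lipschitz $g_N$ and weakly ordered initial data, (2) has a pathwise unique strong solution with integrable interaction. Locally Lipschitz $g_N$ is covered up to explosion by localisation.

Suppose a state has finitely many finite particles, so that $m_0=a+bz+\sum(x_j-z)^{-1}$. Put $\ell(t)=1-\kappa bt$, and define Brownian motions $B_j^*$ by $B_j^*(t/\ell(t))=\int_0^t\ell^{-1}dB_j$. Let $Y$ solve (2) from $x$, with $g_N\equiv a$ and noise $B^*$. Then
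$$X(t)=\ell(t)\,Y(t/\ell(t))\tag{9}$$
solves (2) on $[0,T_*)$ with $g_N(x)$ replaced by $(a+bx)/\ell(t)$.

Set $\sigma_t(z)=\sum(X_j-z)^{-1}$ and $m_t=(a+bz)/\ell(t)+\sigma_t$. Then (P) holds. Itô's formula and the identity
$$-\sum_{j\ne k}\frac1{(X_j-z)^2(X_j-X_k)}=\sigma\sigma'-\tfrac12\sigma''$$
give (Z) for all $z$.

We say that (P) or (Z) holds *with error $r$* if it holds with $dB_j+r_j\,dt$ in place of $dB_j$, and $e_t=\sum_jp(X_j)|r_j|$ is locally integrable. By the same computation, the process $\omega^N$ of Theorem 3(b) is a solution with error $r_j=-\kappa(g_N(X_j)-g_N(0))$.

**A Gronwall inequality.** Below, $M$ denotes a continuous local martingale. An inequality between differentials means the corresponding inequality for all increments.

Let $Z\ge0$ be continuous and adapted, with $dZ\le dM+Z\,dA+dH$, where $A$ and $H$ are continuous, adapted and increasing from $0$. Then
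$$\mathbb P\Big(\sup_{t\le T}Z_t\ge\delta,\ A_T\le u,\ Z_0+H_T\le\varepsilon\Big)\le e^u\varepsilon/\delta.\tag{10}$$
Indeed, $e^{-A}Z\le Z_0+H+\int e^{-A}dM$. Stop when $Z_0+H$ exceeds $\varepsilon$, and use the maximal inequality for nonnegative local martingales.

## 3. The energy inequality

Put $G(x,y)=q(x)p(y)/(x-y)$, with $G=0$ if an argument is infinite. In this section constants depend only on $\beta$.

**Lemma 5.** *Let $x_1\le x_2$ and $\tilde x_1\le\tilde x_2$ in $[-\infty,\infty]$, with equality allowed only at $\pm\infty$. Put $v_j=F(x_j)-F(\tilde x_j)$ and $\bar p_j=p(x_j)+p(\tilde x_j)+v_j^2$. Then*
$$v_1[G(x_1,x_2)-G(\tilde x_1,\tilde x_2)]+v_2[G(x_2,x_1)-G(\tilde x_2,\tilde x_1)]\le8(\bar p_2v_1^2+\bar p_1v_2^2)-c\,\mathcal E,$$
*where $c>0$ is an absolute constant, and*
$$\mathcal E=\log^2\frac{F(x_2)-F(x_1)}{F(\tilde x_2)-F(\tilde x_1)}$$
*if all four points lie in $[-2,2]$, while $\mathcal E=0$ otherwise.*

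*Proof.* We may assume the points finite. The other cases follow by taking limits, approximating for example $(\infty,\infty)$ by $(L,2L)$.

For $u\in[0,1]$ define $x<y$ by $F(x)=F(\tilde x_1)+uv_1$ and $F(y)=F(\tilde x_2)+uv_2$. Since $p=1-F^2$,
$$p(x)\le\bar p_1,\qquad p(y)\le\bar p_2.\tag{11}$$
The left side of the lemma is $\int_0^1\Xi\,du$, where $\Xi=\frac d{du}[v_1G(x,y)+v_2G(y,x)]$. Put
$$\alpha=q(y)v_1,\qquad\gamma=q(x)v_2,\qquad\Delta=\frac{\alpha-\gamma}{x-y}.$$
Using $dx/du=v_1q(x)^{-3}$, $dy/du=v_2q(y)^{-3}$ and $q'=-xq^3$, we find
$$\frac d{du}\,v_1G(x,y)=-\alpha^2\Big[\frac{1+x^2}{(x-y)^2}+\frac x{x-y}\Big]+\alpha\gamma\Big[\frac{1+y^2}{(x-y)^2}-\frac{2y}{x-y}\Big].$$
Adding the symmetric expression gives
$$\Xi=-\Big(1+\frac{x^2+y^2}2\Big)\Delta^2-(x+y)(\alpha+\gamma)\Delta-\frac{\alpha^2+\gamma^2}2+2\alpha\gamma .$$
Since $(x^2+y^2)/2\ge(x+y)^2/4$, completing the square yields
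$$\Xi\le-\Delta^2+\tfrac52(\alpha^2+\gamma^2).$$
With (11), this proves the lemma when $\mathcal E=0$.

Now let all four points lie in $[-2,2]$. Write $\alpha-\gamma=q(y)(v_1-v_2)+(q(y)-q(x))v_2$. Since $|q'|\le1$ and $p\ge1/5$ on $[-2,2]$,
$$\Delta^2\ge\frac{(v_1-v_2)^2}{10(x-y)^2}-v_2^2\ge c\Big(\frac d{du}\log\big(F(y)-F(x)\big)\Big)^2-5\gamma^2 .$$
Integrate in $u$ and apply Jensen's inequality. ∎

For two states, let $\mathcal D$ be the sum of $\mathcal E$ over all neighbouring pairs $(j,j+1)$, and let $K=1+|\zeta|+|\tilde\zeta|+D$. Note that $\sum_j\bar p_j\le K$.

**Proposition 6.** *Let $\omega$ and $\tilde\omega$ be admissible on $[0,T]$. Suppose that $\tilde\omega$ satisfies (P), and that $\omega$ satisfies (P) with error $r$ and the same Brownian motions. Then*
$$dD+c\,\mathcal D\,dt\le dM+C\big(KD+|\zeta-\tilde\zeta|^2\big)dt+2\sqrt D\,e\,dt.\tag{12}$$

*Proof.* By (7) and Itô's formula,
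$$dF(X_j)=q(X_j)^3(dB_j+r_j\,dt)+\Gamma(X_j,\zeta)\,dt+\kappa\sum_{k\ne j}G(X_j,X_k)\,dt,\tag{13}$$
where $\Gamma(x,\zeta)=(2\kappa-\frac32)xq^5-\kappa(\operatorname{Re}\zeta+x\operatorname{Im}\zeta)q^3$. This also holds, trivially, for infinite coordinates.

The functions $q^3=(1-F^2)^{3/2}$, $xq^3=F(1-F^2)$ and $xq^5=F(1-F^2)^2$ are Lipschitz functions of $F$. Hence, with $v_j=F(X_j)-F(\tilde X_j)$, we have $d\langle v_j\rangle\le Cv_j^2\,dt$ and
$$|\Gamma(X_j,\zeta)-\Gamma(\tilde X_j,\tilde\zeta)|\le CK|v_j|+\kappa p(X_j)|\zeta-\tilde\zeta|.$$
Also $\sum_jp(X_j)|v_j|\le\sqrt{KD}$.

Apply Itô's formula to $\sum_{|j|\le n}v_j^2$. At almost every time the finite particles are distinct, so Lemma 5 applies to all pairs of indices in $[-n,n]$. We obtain (12) with the sums on the left restricted to $[-n,n]$, and with the additional term
$$2\kappa\sum_{|j|\le n<|k|}v_j\,[G(X_j,X_k)-G(\tilde X_j,\tilde X_k)]\,dt.$$
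The martingale parts converge as $n\to\infty$. It remains to show that the total variation of the additional term tends to zero in probability. We treat $X$; the argument for $\tilde X$ is the same.

Put $w_{jk}=\int_0^T|G(X_j,X_k)|\,dt$. By Dini's theorem, $X_j\to\pm\infty$ uniformly on $[0,T]$ as $j\to\pm\infty$. Fix $l$. All but finitely many pairs of finite particles with $j\le l<k$ therefore satisfy
$$X_k-X_j\ge\tfrac12\max\big(q(X_j)^{-1},q(X_k)^{-1}\big)\quad\text{on }[0,T].$$
For these pairs, $|G(X_j,X_k)|$ and $|G(X_k,X_j)|$ are at most $2p(X_j)p(X_k)$. The other pairs are integrable by admissibility. So
$$\sum_{j\le l<k}(w_{jk}+w_{kj})<\infty.\tag{14}$$

Next sum (13) over $0\le j\le n$ and integrate over $[0,T]$. The following contributions are bounded in probability, uniformly in $n$:

* the left side, because $1-F\le p$ on $[0,\infty]$;
* the stochastic integrals and the terms with $r$ and $\Gamma$, because $q^3\le p$ and $|\Gamma|\le C(1+|\zeta|)p$;
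* the pairs with $0\le k\le n$, because $|G(x,y)+G(y,x)|\le p(x)p(y)$, the function $1/q$ being 1-Lipschitz;
* the pairs with $k<0$, by (14).

The remaining pairs have $k>n$, and their terms all have the same sign. Hence $\sum_{0\le j\le n<k}w_{jk}$ is bounded in probability. By symmetry and (14), so is $J_n=\sum_{|j|\le n<|k|}w_{jk}$. Finally,
$$\int_0^T\sum_{|j|\le n<|k|}|v_j\,G(X_j,X_k)|\,dt\le2\sum_{|j|\le l,\ |k|>n}w_{jk}+J_n\sup_{|j|>l,\ t\le T}|v_j(t)|.$$
Let $n\to\infty$, using (14), and then let $l\to\infty$. ∎

**Proposition 7 (stability).** *Let $\tilde\omega$ be a solution in $\mathcal S$, and let $\omega$ be a solution with error $r$ and the same Brownian motions. Let $R\ge1$ and $0<\varepsilon\le\delta\le1$. The probability that*
$$\sup_{t\le T}d(\omega_t,\tilde\omega_t)\ge\delta,\qquad\sup_{t\le T}|\tilde\zeta_t|\le R,\qquad d(\omega_0,\tilde\omega_0)+\int_0^T\mathbf 1_{\{|\zeta_t|\le R+1\}}e_t\,dt\le\varepsilon$$
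*all hold is at most $5e^{CR^2T}\varepsilon/\delta$.*

*Proof.* We have $m'(\mathrm i)=\operatorname{Im}\zeta+\sum\phi_1(x_j)$ and $m''(\mathrm i)=\sum\phi_2(x_j)$, where
$$\phi_1(x)=\frac{2\mathrm i}{(x-\mathrm i)^2(x+\mathrm i)},\qquad\phi_2(x)=\frac2{(x-\mathrm i)^3}.$$
Both functions satisfy $|d\phi/dF|\le6q$. By (11),
$$\sum_j|\phi(X_j)-\phi(\tilde X_j)|\le6\sum_j\bar p_j^{1/2}|v_j|\le6\sqrt{KD}.$$
Also $|m'(\mathrm i)|\le|\zeta|$. So the drifts of $\zeta$ and $\tilde\zeta$ differ by at most $CK^{3/2}d(\omega,\tilde\omega)+e$.

The function $(x-\mathrm i)^{-2}$ is 2-Lipschitz in $F$, so the quadratic variation of $\zeta-\tilde\zeta$ grows at rate at most $4D$. Together with (12), the process $Z=d(\omega,\tilde\omega)^2$ therefore satisfies
$$dZ\le dM+CK^2Z\,dt+4\sqrt Z\,e\,dt.$$
Stop when $Z$ reaches $\delta^2$. On the event in the statement, $|\zeta|\le R+1$ and $K\le5R$ until that time. Now apply (10), with $Z_0+H_T\le5\delta\varepsilon$. ∎

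## 4. Proof of Theorem 3

Pathwise uniqueness follows from Proposition 7 by letting $\varepsilon\to0$.

For existence, fix $T<T_*$. Define $\omega_0^n$ by keeping $x_j$ for $|j|\le n$, sending the other particles to $\pm\infty$, and keeping $\operatorname{Re}\zeta$ and $b$. Then $\omega_0^n\to\omega_0$. Let $\omega^n$ be the corresponding solutions (9).

**Step 1: a bound on $\zeta^n$.** For $L\ge1$ put $\eta_L(t)=m^n_t(\mathrm iL)/L-\mathrm ib/\ell(t)$. Then $\operatorname{Im}\eta_L=\sum_j|X^n_j-\mathrm iL|^{-2}$, so
$$|(m^n_t)'(\mathrm iL)-b/\ell|\le|\eta_L|,\qquad|(m^n_t)''(\mathrm iL)|\le2|\eta_L|.$$
Use (Z) and $(b/\ell)'=\kappa(b/\ell)^2$. While $|\eta_L|\le1$, the drift of $\eta_L$ is at most $C_T|\eta_L|$ in modulus, and its quadratic variation grows at rate at most $L^{-4}$. By (10), for $\delta\le1$,
$$\mathbb P\Big(\sup_{t\le T}|\eta_L(t)|\ge\delta\Big)\le C_T\,\delta^{-2}\big(|\eta_L(0)|^2+L^{-4}\big).\tag{15}$$
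By (4),
$$|\eta_L(0)|\le\frac{|\operatorname{Re}\zeta_0|}L+\sum_{j\in\mathbb Z}p(x_j)\Big(\frac{L^{-2}+x_j^2}{L^2+x_j^2}\Big)^{1/2}.$$
This bound does not depend on $n$, and it tends to $0$ as $L\to\infty$. By the last inequality in (5), $\sup_{t\le T}|\zeta^n_t|$ is bounded in probability.

**Step 2: the limit.** By Proposition 7, $(\omega^n)$ is Cauchy in probability in $C([0,T],\mathcal S)$. Its limit $\omega$ is adapted to the Brownian filtration.

Equation (Z) passes to the limit for each $z$, by Lemma 4 and because $(x-z)^{-2}$ is Lipschitz in $F$. The estimate (15) also passes to the limit. Letting $L\to\infty$ in it and using (5) gives $b(\omega_t)=b/\ell(t)$ for all $t\le T$.

**Step 3: finite particles stay finite.** Let $x_k$ be finite and $n\ge|k|$. Put $\psi(x)=\frac12\log(1+x_+^2)$ and $\Psi=\sum_{j\le k}\psi(X^n_j)$. The initial value of $\Psi$ is bounded in $n$. The number $\nu$ of indices $j\le k$ with $X_j^n>0$ is at most $C(|\zeta^n|+\Psi)$.

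By (6), interactions with particles of index greater than $k$ contribute nonpositively to the drift of $\Psi$. For the other terms use (8), with $h(x)=x_+$:
$$\mathcal A\psi\le Cp+\kappa|\zeta^n|\mathbf 1_{\{x>0\}},\qquad k_\psi(x,y)\le p(x)p(y)+q(x)q(y)\mathbf 1_{\{x,y>0\}}.$$
By Cauchy–Schwarz, the last term sums to at most $\nu|\zeta^n|$. Thus
$$d\Psi\le dM+C(1+|\zeta^n|)^2(1+\Psi)\,dt.$$
By (10), $\sup_{t\le T}X_k^n(t)$ is bounded above in probability. The lower bound is symmetric.

**Step 4: equation (P).** Pass to a subsequence that converges almost surely. Fix a rational $t_1\in[0,T)$, a rational $\delta>0$, and an interval $I=[k,l]$ of indices of finite particles. Put $f_j=-\kappa m^I_t(X_j)$ for $j\in I$, and define $f_j^n$ likewise. Let $\tau$ be the first time $t\ge t_1$, capped at $T$, at which
$$\min(X_k-X_{k-1},\,X_{l+1}-X_l)\le\delta\quad\text{or}\quad\max_{j\in I}|f_j|\ge1/\delta.$$
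By Lemma 4, $f^n\to f$ uniformly on $[t_1,\tau)$.

Let $Y$ solve the $|I|$-particle system (2) with zero external field, started from $X_I(t_1)$ and driven by $B_j+\int f_j\mathbf 1_{[t_1,\tau)}dt$. It exists by [CeL] and Girsanov's theorem. The interaction is the gradient of a concave function on the ordered chamber. Hence, for $t_1\le t\le\tau$,
$$|X^n_I(t)-Y(t)|\le|X^n_I(t_1)-X_I(t_1)|+\int_{t_1}^t|f^n-f|\,du\to0.$$
So $X_I=Y$ on $[t_1,\tau]$. On this interval, (P) holds for $j\in I$ with integrable interaction.

Given a finite particle $j$ and a time $t_0$, take $I=\{k:X_k(t_0)=X_j(t_0)\}$. One of the countably many intervals $[t_1,\tau]$ is then a neighbourhood of $t_0$ in $[0,T]$. By compactness, $\omega$ is admissible and satisfies (P) on $[0,T]$.

**Step 5: continuity and part (b).** Continuity in $\omega_0$ follows from Proposition 7, since $b$ is upper semicontinuous. In particular the solution has a version that is measurable in $\omega_0$, which defines it for random initial states.

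For (b), use Skorokhod's representation to make the initial states converge almost surely, and drive all systems by the same Brownian motions. Proposition 7 and (E) give convergence in probability. The last assertion follows from $\sum_jp(X^N_j)|X^N_j|\le(N|\zeta^N|)^{1/2}$. ∎

## 5. Proof of Theorem 2

**Lemma 8.** *For a continuous path $(\omega_t)_{t\le T}$ in $\mathcal S$, the following are equivalent:*

1. *$m_t(\mathrm iL)\to a+\mathrm i\pi\rho$ uniformly in $t$, as $L\to\infty$ through the integers;*
2. *$X$ is regular and $m_t=a+s_t$.*

*Proof.* In both cases $b\equiv0$. By (5), convergence along the integers implies convergence along the reals. Let $\nu_{t,L}=L^{-1}\sum_j\delta_{X_j(t)/L}$, the measure in the Herglotz representation of $z\mapsto m_t(Lz)$.

Assume statement 1. Along any sequence $(t_n,L_n)$ with $L_n\to\infty$, the functions $m_{t_n}(L_nz)$ converge to $a+\mathrm i\pi\rho$ on the imaginary axis. By Vitali's theorem they converge on the upper half-plane, so $\nu_{t_n,L_n}\to\rho\,du$ vaguely. It follows that all coordinates are finite. Since $X_0$ is then bounded, $X_j(t)/j\to1/\rho$ uniformly.

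This density property thus holds under either statement. It implies that, uniformly in $t$, $\operatorname{Im}m_t(\mathrm iL)=\int p\,d\nu_{t,L}\to\pi\rho$ and
$$\operatorname{Re}m_t(\mathrm iL)-\operatorname{Re}\zeta_t+P_L(t)=\int\Big(\frac u{1+u^2}-\frac{\mathbf 1_{\{|u|\ge1\}}}u\Big)\nu_{t,L}(du)+O\Big(\frac{|\zeta_t|}L\Big)\to0.$$
The limit is zero because the integrand is odd, bounded and $O(|u|^{-3})$. Finally, $m_t-s_t=\operatorname{Re}\zeta_t-\lim_LP_L(t)$ whenever that limit exists. The equivalence follows. ∎

**Existence.** Take the solution of Theorem 3 with $m_0=a+s_0$. It has $b\equiv0$, and $m_0(\mathrm iL)\to a+\mathrm i\pi\rho$ by Lemma 8.

The continuous functions $S_L(t)=\operatorname{Im}m_t(\mathrm iL)/L$ decrease to zero as $L\to\infty$. By Dini's theorem they do so uniformly on $[0,T]$. By (Z) and (5), $u_L(t)=m_t(\mathrm iL)-m_0(\mathrm iL)$ satisfies
$$|u_L(t)|\le|M_L(t)|+C\int_0^tS_L\,\big(|u_L|+|m_0(\mathrm iL)|+1\big)\,dt'.$$
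The local martingale $M_L$ has quadratic variation at most $L^{-2}\int|\zeta|\,dt$. After stopping when $|\zeta|$ reaches $R$, Doob's inequality gives $\sum_{L\in\mathbb N}\mathbb E\sup_{t\le T}|M_L|^2<\infty$.

Hence $\sup_{t\le T}|u_L|\to0$ almost surely, by Gronwall's lemma. By Lemma 8, $X$ is regular and $m_t=a+s_t$. So (P) is equation (3).

**Uniqueness.** Let $X$ be any regular solution of (3). Put $f(x)=(x-\mathrm i)^{-1}$ and $f_L(x)=f(x)\chi(x/L)$. The sum $\sum f_L(X_j)$ is an average of sharply truncated sums, so it converges to $s_t(\mathrm i)$ uniformly on $[0,T]$. Hence $\zeta_t=a+s_t(\mathrm i)$ is continuous, and $(X,\zeta)$ is admissible, has $b\equiv0$ and satisfies (P). By Theorem 3 it suffices to verify (Z) at $z=\mathrm i$.

Apply (8) to $f_L$ and let $L\to\infty$. The martingale and one-particle terms converge, because $|f_L'|+|f_L''|\le Cp$.

For the pair terms, $h=(f-f_L)'/p$ satisfies $|h'(x)|\le CL/(L^2+x^2)$ and $h(\pm\infty)=-1$. It is therefore a Lipschitz $\pi$-periodic function of $\arctan(x/L)$, which means that
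$$\Big|\frac{h(x)-h(y)}{x-y}\Big|\le\frac{CL}{|x-\mathrm iL||y-\mathrm iL|}.$$
Since $q(x)q(y)|1+xy|\le1$, regularity gives, uniformly on $[0,T]$,
$$\sum_{j<k}|k_{f-f_L}(X_j,X_k)|\le CL\Big(\sum_j\frac{q(X_j)}{|X_j-\mathrm iL|}\Big)^2=O\Big(\frac{\log^2L}L\Big).$$
So $\zeta$ has martingale part $\sum\int f'(X_j)\,dB_j$, and its drift is given by (8) for $f$.

Now $f=xp+\mathrm ip$, $f'=-f^2$ and $k_f(x,y)=\mathrm i[f(x)^2p(y)+f(y)^2p(x)]$. The drift therefore equals
$$\kappa\zeta\sum_jf(X_j)^2+(1-\kappa)\sum_jf(X_j)^3,$$
which is the drift in (Z). ∎

**Remark.** Let $x$ be regular and $m_0=a+bz+s_0$ with $b>0$. The transformation (9) passes to the limit in §4, and $Y$ becomes the regular solution of (3). So $X$ solves (3) with $a$ replaced by $(a+bX_j)/(1-\kappa bt)$. For regular data and all $\beta>0$, this justifies the equation proposed in [AL] for $\beta=2$.

## 6. Proof of Theorem 1

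Until §6.5 we take $U=V$. Let $x$ have law (1), and put $\lambda_j=\theta+x_j/N$ and $m^N(z)=V'(\theta)+\sum(x_j-z)^{-1}$. Write $\phi[x,y]$ for the divided difference of $\phi$, equal to $\phi'(x)$ on the diagonal. Put $\partial_\phi=\sum_j\phi(x_j)\partial_j$.

The density (1) is in $W^{1,1}_{\rm loc}$ because $\beta>0$. Let $\phi\in C_c^\infty$, and let $\Phi$ be a bounded symmetric $C^1$ function with bounded gradient. Integration by parts gives
$$\mathbb E\,\partial_\phi\Phi=-\mathbb E\,\Phi\Lambda_\phi,\qquad\Lambda_\phi=\sum_j\phi'(x_j)+\beta\sum_{j<k}\phi[x_j,x_k]-\beta\sum_jV'(\lambda_j)\phi(x_j).\tag{16}$$

### 6.1 Global facts

Our assumption implies $V(x)/\log|x|\to\infty$. By [AGZ, §2.6], $\mu_N=N^{-1}\sum\delta_{\lambda_j}$ converges weakly in probability to the unique minimiser $\mu_V$ of $2\int V\,d\mu-\iint\log|x-y|\,d\mu\,d\mu$. This measure has compact support and no atoms.

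In (16) take $\Phi=1$ and $\phi(x)=N\lambda\chi(\lambda/L)$, where $\lambda=\theta+x/N$. Since $\lambda V'(\lambda)$ is bounded below, letting $L\to\infty$ gives
$$\sup_N\mathbb E\int|\lambda V'(\lambda)|\,d\mu_N<\infty.$$
Hence $\int g\,d\mu_N\to\int g\,d\mu_V$ in $L^1$ for every continuous $g=o(|\lambda V'(\lambda)|)$. Also, (16) extends by cutoff to $\phi(x)=(x-z)^{-1}$.

Put $W(\lambda)=V'[\lambda,\theta]$. For $N\ge L$ we have $q(x_j)\le q(L(\lambda_j-\theta))$. Letting $N\to\infty$ and then $L\to\infty$ gives
$$\mathbb E\,\frac1N\sum_jq(x_j)|W(\lambda_j)|\to0.\tag{17}$$

We recall the formula for the density (cf. [DKM]). Minimality of $\mu_V$ under $\lambda\mapsto\lambda+tf(\lambda)$ gives $\iint f[\lambda,\lambda']\,d\mu_V\,d\mu_V=2\int V'f\,d\mu_V$. For $f=(\lambda-w)^{-1}$ this reads
$$\Big(V'(\theta)+\int\frac{d\mu_V}{\lambda-w}\Big)^2=V'(\theta)^2-2\int W(\lambda)\frac{\lambda-\theta}{\lambda-w}\,d\mu_V .$$
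This holds for every real $\theta$. For $w=\theta+\mathrm i\eta$, the right side is bounded in $\eta>0$, locally uniformly in $\theta$. Letting $\eta\downarrow0$ shows that $\mu_V$ has a continuous density, given by
$$\pi^2\rho_V(\theta)^2=\Big(2\int W\,d\mu_V-V'(\theta)^2\Big)_+.\tag{18}$$

System (2) does not explode, because the drift of $\sum\lambda_j^2$ is bounded above. To see that it preserves (1), we use the superposition principle [Tr, Theorem 2.5]: a weakly continuous probability solution of a Fokker–Planck equation with integrable coefficients is the marginal flow of a solution of the martingale problem. The measure (1) solves the stationary equation, and the drift is integrable against it. Uniqueness for (2) then gives stationarity.

By stationarity, the expectation of the integral in (E) is at most $T$ times the quantity in (17). So (E) holds.

### 6.2 Tightness and a local law

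Let $y=\operatorname{Im}z\ge1$ and $\phi(x)=(x-z)^{-1}$. Put $m=m^N(z)$ and $Q=m^2+\pi^2\rho^2$. A direct computation gives
$$-\Lambda_\phi=\kappa Q+(1-\kappa)m'+\kappa\Theta_N,\qquad\Theta_N=\frac2N\sum_jW(\lambda_j)\frac{x_j}{x_j-z}-V'(\theta)^2-\pi^2\rho^2 .$$
By (17) and (18), $\mathbb E|\Theta_N|\to0$ for fixed $z$.

In (16) take $\Phi=\bar Q(1+\varepsilon|Q|^2)^{-1/2}$. This is a bounded 1-Lipschitz function of $Q$, and $\Phi Q\ge|\Phi|^2$. By (5),
$$|m'|\le\frac{|m|}y,\qquad|\partial_\phi\Phi|\le2|m|\sum_j|x_j-z|^{-3}\le\frac{2|m|^2}{y^2}.$$
Applying Young's inequality to $\Phi m'$, we obtain
$$\mathbb E\,\Phi Q\le C_0\,y^{-2}\,\mathbb E|m|^2+o(1)\qquad(N\to\infty),$$
where $C_0$ depends only on $\beta$.

Now $|m|^2\le|Q|+\pi^2\rho^2$. For $\varepsilon\le(4C_0)^{-2}$ we also have $C_0|Q|\le\frac12\Phi Q+4C_0^2$. All expectations are finite for fixed $N$. So, with $C$ independent of $z$ and $\varepsilon$,
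$$\limsup_N\mathbb E|m^N(z)|^2\le C,\qquad\limsup_N\mathbb E\,\Phi Q\le C/y^2.\tag{19}$$

By Lemma 4, the states $\omega_0^N$ are tight. Let $\omega_0$ be a limit in law along a subsequence. Let $N\to\infty$ and then $\varepsilon\to0$ in (19). Since $|Q|\ge\pi\rho\,|m-\mathrm i\pi\rho|$, we get
$$\mathbb E|m_0(z)-\mathrm i\pi\rho|^2\le C/(\operatorname{Im}z)^2\qquad(\operatorname{Im}z\ge1).\tag{L}$$
Summing over $z\in\mathrm i\mathbb N$ and using Lemma 8, we see that almost surely the configuration of $\omega_0$ is regular and $m_0=s_0$. This is the source of the SDE gap: the distant particles cancel the constant $V'(\theta)$ exactly.

By Theorem 3(b) and stationarity of the finite systems, the solution started from $\omega_0$ satisfies
$$m_t\text{ has the same law as }m_0\text{ for every }t.\tag{S}$$
Collision times have Lebesgue measure zero, so (S) implies that the point process of $\omega_0$ is simple.

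### 6.3 Translation invariance

For real $\phi\in C_c^\infty$, differentiation gives
$$\partial_\phi\Lambda_\phi=\Lambda_{\phi\phi'}-\sum_j\phi'(x_j)^2-\beta\sum_{j<k}\phi[x_j,x_k]^2-\frac\beta N\sum_jV''(\lambda_j)\phi(x_j)^2 .$$
By (19), the last term has expectation $O(1/N)$. Use (16) with $\Phi=\Lambda_\phi$, together with $\mathbb E\Lambda_{\phi\phi'}=0$. This gives
$$\mathbb E\Lambda_\phi^2\le C\,\mathbb E\sum_{j,j'}\phi[x_j,x_{j'}]^2+o(1).$$

Take $\phi=n^{-1}\sum_{k=n+1}^{2n}\chi_k$, where $\chi_k=\chi(\cdot/2^k)$. We have
$$|\chi_k[x,y]|\le\frac{C2^k}{|x-\mathrm i2^k||y-\mathrm i2^k|}.$$
For $k\le l$, checking each dyadic range of $|x|$ gives
$$\frac1{|x-\mathrm i2^k||x-\mathrm i2^l|}\le\frac4{2^l}\sum_{h=k}^l\frac{2^h}{x^2+4^h}.$$
Therefore
$$\sum_{j,j'}\big|\chi_k[x_j,x_{j'}]\,\chi_l[x_j,x_{j'}]\big|\le C2^{k-l}\Big(\sum_{h=k}^l\operatorname{Im}m^N(\mathrm i2^h)\Big)^2 .$$
By (19), the limit superior of the expectation is at most $C2^{k-l}(l-k+1)^2$. Summing over $k$ and $l$ gives $\limsup_N\mathbb E\Lambda_\phi^2\le C/n$.

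Let $\Phi_u=\exp(-\sum f(x_j+u))$, with $0\le f\in C_c^\infty$. For large $n$ we have $\partial_\phi\Phi_u=\partial_u\Phi_u$, so (16) gives $|\mathbb E\,\partial_u\Phi_u|\le\|\Lambda_\phi\|_2$. Local particle counts are bounded in $L^2$ by (19), so we may let $N\to\infty$ along the subsequence, and then let $n\to\infty$.

For the limit we obtain $\partial_u\mathbb E\Phi_u=0$. Hence the point process of $\omega_0$ is translation invariant. By (L), its intensity is $\rho$.

### 6.4 Uniqueness of the limit point

**Proposition 9.** *Let $\omega_0$ and $\tilde\omega_0$ be random states with $x_0\le0\le x_1$ and $\tilde x_0\le0\le\tilde x_1$. Suppose that both satisfy (L) and (S), and that their point processes are translation invariant. Then the two point processes have the same law.*

*Proof.* **Step 1: rigidity.** Let $n(I)$ be the number of points in $I$. Since $n((k,k+1])\le2\operatorname{Im}m_0(k+\mathrm i)$, these counts are bounded in $L^2$. For $u\ge2$,
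$$\frac1\pi\operatorname{Im}\int_{\mathrm i}^{u+\mathrm i}(m_0(z)-\mathrm i\pi\rho)\,dz=\sum_j\varphi_u(x_j)-\rho u,\qquad\varphi_u(x)=\frac1\pi\int_0^up(x-t)\,dt.$$
Deform the contour to the polygon through $\mathrm iu$ and $u+\mathrm iu$. By (L), the left side has $L^2$ norm $O(\log u)$. Also
$$\sum_k\sup_{(k,k+1]}|\varphi_u-\mathbf 1_{(0,u]}|=O(\log u).$$
Hence $\|n((0,u])-\rho u\|_2\le C\log u$, and likewise on the negative axis. The Borel–Cantelli lemma along $u=k^{3/2}$, with monotonicity in between, gives
$$x_j=j/\rho+O(|j|^{2/5})\quad\text{as }|j|\to\infty,\text{ almost surely}.\tag{20}$$
The same holds for $\tilde x$.

**Step 2: dissipation at scale $L$.** Run the two solutions with the same Brownian motions, and rescale both by
$$X^L_j(t)=X_j(L^2t)/L,\qquad m^L_t(z)=L\,m_{L^2t}(Lz).$$
The rescaled processes are admissible and satisfy (P) with the rescaled Brownian motions. Let $D^L$ and $\mathcal D^L$ be the quantities of Proposition 6 for this pair. By (20), with a random constant,
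$$D_0^L\le CL^{-2}\sum_j(1+|j|)^{4/5}q(j/L)^6=O(L^{-1/5}).$$
By (L) and (S), $\mathbb E|\zeta_t^L-\mathrm i\pi\rho L|^2\le C$, and the same holds for $\tilde\zeta^L_t$. Therefore
$$\mathbb E\int_0^{1/L}(|\zeta^L|+|\tilde\zeta^L|)\,dt\le C,\qquad\mathbb E\int_0^{1/L}|\zeta^L-\tilde\zeta^L|^2\,dt\le C/L.$$
Apply (12) and (10) to $Z=D^L+c\int\mathcal D^L\,dt$, stopped when it reaches $1$. We obtain
$$\sup_{t\le1/L}D^L_t+\int_0^{1/L}\mathcal D^L_t\,dt\to0\quad\text{in probability}.$$
So the average of $\mathbb E\min(1,D_t^L+\mathcal D^L_t/L)$ over $t\in[0,1/L]$ tends to zero. We can therefore choose deterministic times $t_L$ such that
$$D^L_{t_L}+\mathcal D^L_{t_L}/L\to0\quad\text{in probability}.\tag{21}$$

**Step 3: comparison of gaps.** Let $y=X(L^2t_L)$ and $\tilde y=\tilde X(L^2t_L)$. By (S), their point processes have the two original laws, and they are simple. For $\varphi\in C_c^\infty((0,\infty)^k)$ put
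$$A_L(y)=\frac1L\sum_j\chi(2y_j/L)\,\varphi(y_{j+1}-y_j,\dots,y_{j+k}-y_{j+k-1}).$$
Let $J$ be the set of indices that contribute to $A_L(y)$ or to $A_L(\tilde y)$. Then $|J|/L$ is bounded in $L^2$.

Put $\delta_L=L^{-1}+(D^L_{t_L})^{1/2}$, and suppose that $\delta_L$ is small. For $j\in J$, all the points $y_l/L$ and $\tilde y_l/L$ with $j\le l\le j+k$ then lie in a subinterval of $[-2,2]$ of length $O(\delta_L)$. By the mean value theorem, for $j\le l<j+k$,
$$\log\frac{y_{l+1}-y_l}{\tilde y_{l+1}-\tilde y_l}=\log\frac{F(y_{l+1}/L)-F(y_l/L)}{F(\tilde y_{l+1}/L)-F(\tilde y_l/L)}+O(\delta_L).$$
The function $\varphi$ is Lipschitz in the logarithms of its arguments. By Cauchy–Schwarz and (21),
$$|A_L(y)-A_L(\tilde y)|\le\frac CL\Big(\delta_L|J|+\sqrt{|J|\,\mathcal D^L_{t_L}}\Big)\to0\quad\text{in probability}.$$
Both variables are bounded in $L^2$, so the difference of their expectations tends to zero.

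By Campbell's formula, $\mathbb EA_L(y)$ equals $\rho\int\chi(2u)\,du$ times the Palm expectation of $\varphi$ at the first $k$ gaps. This does not depend on $L$. So the first $k$ gaps have the same law under the two Palm measures, for every $k$.

For a simple, almost surely nonempty, stationary point process of finite intensity on $\mathbb R$, the gaps form a stationary sequence under the Palm measure, and their law determines the process [DV, §13.3]. The proposition follows. ∎

### 6.5 Conclusion

By §§6.2–6.4, all subsequential limits have the same point process law, and this law depends only on $\beta$ and $\rho$.

Consider $V(x)=\pi^2\rho^2x^2/4$ and $\theta=0$, for which (18) gives density $\rho$. Valkó and Virág [VV] prove that in this Gaussian case the point process converges to $\mathrm{Sine}_\beta$, here scaled to intensity $\rho$. So the common law is $\mathrm{Sine}_\beta$.

The limit almost surely has no point at $0$, and $m_0=s_0$. Hence the point process determines the state, and the whole sequence $\omega^N_0$ converges in law.

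For general $U$, the initial Stieltjes transform is shifted by the constant $a=U'(\theta)-V'(\theta)$. The initial states therefore converge to the state with $m_0=a+s_0$, which has $b=0$. Condition (E) holds by §6.1 if $U=V$. If $U'$ is Lipschitz, it holds with $\varepsilon_N=O(1/N)$.

Theorem 3(b) now gives convergence in $C([0,T],\mathcal S)$ for every $T$. By §5, the limit is the regular solution of (3). All its coordinates are finite, so the labelled paths converge as claimed. ∎
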